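\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ib}{\mathfrak{b}}
\newcommand{\ic}{\mathfrak{c}}
\newcommand{\ip}{\mathfrak{p}}
\newcommand{\ph}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Second bounded cohomology of linear groups]{Second bounded cohomology and quasimorphisms of linear groups over commutative rings}
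\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Linear groups, commutative rings, bounded cohomology, quasimorphisms, universal lattices, property (TT)}
\subjclass[2020]{20G35, 20J06, 20H25}

\begin{document}

\begin{abstract}
In this paper we study the groups lying between $E_n(R)$ and $\GL_n(R)$, where $n\ge 3$ and $R$ is an arbitrary commutative ring with~$1$. We prove that the second real bounded cohomology of each of them is zero. In particular, every quasimorphism on $E_n(R)$ is bounded. For $\SL_n(F[x])$, with $F$ a field, this settles a question of Ab\'ert and Monod for all $n\ge3$; Mimura had settled it for $n\ge 6$. Together with another theorem of Mimura, our result shows that all universal lattices $\SL_n(\Z[z_1,\dots,z_k])$, $n\ge3$, have Monod's property~(TT). We also recall examples showing that the case $n=2$ and the symplectic groups have to be excluded.
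\end{abstract}

\maketitle

\section{Introduction. Historical overview}

\subsection{Quasimorphisms and bounded cohomology of arithmetic groups}

A function $f\colon\Gamma\to\R$ on a group is a \emph{quasimorphism} if its \emph{defect}
$$
D(f)=\sup_{g,h\in\Gamma}|f(gh)-f(g)-f(h)|
$$
is finite. The coboundary of a quasimorphism is a bounded $2$-cocycle. Its class in the bounded cohomology group $H^2_b(\Gamma,\R)$ is zero exactly when $f$ is at a bounded distance from a homomorphism. By a theorem of C.\,Bavard~\cite{Bavard}, all quasimorphisms on a perfect group are bounded if and only if its stable commutator length vanishes. The latter means that each power $g^j$ of a fixed element is a product of $o(j)$ commutators.

Free groups and the group $\SL_2(\Z)$ have many unbounded quasimorphisms, as the construction of R.\,Brooks~\cite{Brooks} shows. In higher rank the situation is opposite. D.\,Carter and G.\,Keller~\cite{CK} proved that for $n\ge3$ every element of $\SL_n(\mathcal O)$, where $\mathcal O$ is the ring of integers of a number field, is a product of a bounded number of elementary matrices. This rules out unbounded quasimorphisms. M.\,Burger and N.\,Monod~\cite{BM1,BM2} then studied the second bounded cohomology of general higher rank lattices, using the ambient Lie group.

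These results led Monod~\cite{MonodBook} to the following strengthening of Kazhdan's property~(T).

\begin{defn}
Let $\pi$ be a unitary representation of $\Gamma$ on a Hilbert space~$V$. A map $b\colon\Gamma\to V$ is a \emph{quasi-cocycle} if $\|b(gh)-b(g)-\pi(g)b(h)\|$ is bounded on $\Gamma\times\Gamma$. The group $\Gamma$ has \emph{property} (TT) if all quasi-cocycles for all its unitary representations are bounded.
\end{defn}

\subsection{Polynomial rings and universal lattices}

Over a general ring there is no ambient Lie group, and bounded generation can fail. W.\,van der Kallen~\cite{vdK} showed that it fails for $\SL_3(\C[x])$. R.\,K.\,Dennis and L.\,Vaserstein~\cite{DV} showed that even the commutator length of $\SL_n(\C[x])$ is unbounded. M.\,Ab\'ert and N.\,Monod asked whether the groups $\SL_n(F[x])$, where $F$ is a field, can have unbounded quasimorphisms (see~\cite{MonodICM,Mim1}). M.\,Mimura answered this for large~$n$.

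\begin{thm}[\cite{Mim1}]\label{MimEuclid}
If $R$ is a Euclidean ring and $n\ge6$, then every quasimorphism on $\SL_n(R)$ is bounded.
\end{thm}

The groups $\SL_n(\Z[z_1,\dots,z_k])$, $n\ge3$, are called \emph{universal lattices}. The elementary group $E_n(R)$ over any finitely generated commutative ring is a quotient of one of them. Y.\,Shalom and L.\,Vaserstein proved that they have property~(T), see~\cite{Shalom} and also~\cite{EJ}. Mimura~\cite{Mim2,Mim3} obtained property~(TT) for them, except for the trivial representation.

\begin{thm}[\cite{Mim3}]\label{MimTT}
Let $n\ge3$, and let $\pi$ be a unitary representation of $\SL_n(\Z[z_1,\dots,z_k])$ without non-zero invariant vectors. Then every quasi-cocycle for $\pi$ is bounded.
\end{thm}

The remaining case is that of quasimorphisms, and as far as we know it has stayed open. Displacement and stability arguments (see~\cite{Kotschick,Mim1}) require $n$ to be large compared with the stable rank of the ring. They do not apply when $n$ is fixed and the number of variables grows.

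\subsection{Bounded expressions without bounded generation}

A general element of $E_n(R)$ may have no short expression in the root elements, but some elements always do. The following is the linear case of a theorem of A.\,Stepanov.

\begin{thm}[\cite{Stepanov}]\label{Step}
For every $n\ge3$ there is a constant $L$ such that, over any commutative ring~$R$, the commutator of any two elements of $E_n(R)$ is a product of at most $L$ root elements.
\end{thm}

E.\,Bunina and P.\,Gvozdevsky~\cite{BG} used Stepanov's uniform bound for the conjugates of root elements to prove that central quotients of Chevalley groups are regularly bi-interpretable with their rings, under mild invertibility assumptions. Their key idea is to handle an element $g$ through the conjugates of root elements by~$g$. These conjugates have a description of bounded size, the same over all rings, however long $g$ is. In the present paper we apply this idea to bounded cohomology.

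\section{Main results}

All rings in this paper are commutative with~$1$, and all groups are regarded as discrete. We consider the following question.

\medskip

{\bf Problem $(*)$.} \emph{Let $n\ge3$. For which rings $R$ does the group $E_n(R)$ have an unbounded quasimorphism or, more generally, a non-zero class in $H^2_b(E_n(R),\R)$?}

\medskip

The answer is that there are no such rings. In short, we prove the following:

\smallskip

{\bf 1.} The second bounded cohomology of $E_n(R)$, $\SL_n(R)$ and $\GL_n(R)$ vanishes.

\smallskip

{\bf 2.} The powers of an element of $E_n(R)$ have sublinear length in the root elements, uniformly in~$R$.

\smallskip

{\bf 3.} All universal lattices have property~(TT).

\medskip

The precise statements are contained in two theorems. The first one concerns cohomology.

\begin{thm}\label{Main}
Let $R$ be a commutative ring, let $n\ge3$, and let $E_n(R)\le\Lambda\le\GL_n(R)$. Then
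$$
H^2_b(\Lambda,\R)=0.
$$
\end{thm}

The second one concerns quasimorphisms and word length.

\begin{thm}\label{Quasi}
Let $n\ge3$.
\begin{enumerate}
\item For every commutative ring $R$, all quasimorphisms on $E_n(R)$ are bounded, and the stable commutator length of $E_n(R)$ is zero. In particular, this holds for $\SL_n(F[x])$ over any field~$F$.
\item For all $\ell\ge1$ and $\varepsilon>0$ there is $j_0$ with the following property. If $R$ is a commutative ring, $g\in E_n(R)$ is a product of $\ell$ root elements and $j\ge j_0$, then $g^j$ is a product of at most $\varepsilon j$ root elements.
\item For every conjugation-invariant norm $\nu$ on $E_n(R)$ and every $g\in E_n(R)$ we have $\nu(g^j)/j\to0$.
\item If $R$ is a finitely generated commutative ring, then $E_n(R)$ has property~\emph{(TT)}. In particular, this holds for $\SL_n(\Z[z_1,\dots,z_k])$.
\end{enumerate}
\end{thm}

\begin{rem}
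Several ingredients of the proof have classical sources.

$\bullet$ The comparison of the matrices $1+KZ$ and $1+ZK$ goes back to the lemmas of Whitehead and Vaserstein in algebraic $K$-theory. The usual argument doubles the size of the matrices. Our main task is to carry out the comparison inside $\SL_n$.

$\bullet$ The passage to a companion matrix is the single-input feedback normal form of linear control theory. For $2\times2$ matrices it is close to the use of the Cayley--Hamilton theorem in~\cite{CK}.

$\bullet$ The form~\eqref{transv} for the conjugates of root elements comes from A.\,Suslin~\cite{Suslin}. The induction over ideals is in the spirit of the localization--completion method of A.\,Bak~\cite{Bak}.

\smallskip

We do not claim bounded generation for any ring, and we prove nothing new for root systems other than~$A_{n-1}$.
\end{rem}

\section{Basic notations and useful facts about linear groups and bounded cocycles}

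We write $e_1,\dots,e_n$ for the standard columns and $x_{ij}(a)=1+ae_ie_j^\top$, $i\ne j$, for the root elements. They generate $E_n(R)$. For an ideal $\ia$, the principal congruence subgroups are $\GL_n(R,\ia)$ and $\SL_n(R,\ia)$. The subgroup generated by all $x_{ij}(a)$ with $a\in\ia$ is $E_n(\ia)$, and its normal closure in $E_n(R)$ is $E_n(R,\ia)$. A principal ideal is often replaced by its generator in this notation.

We put $R_s=R[1/s]$. The group generated by $E_m(R)$ and the invertible diagonal matrices is $\GE_m(R)$; over a local ring it equals $\GL_m(R)$. For $m\le n$ we identify $\SL_m(R)$ with the upper left corner of $\SL_n(R)$.

We will use the following known results.

\begin{thm}\label{Facts}
Let $n\ge3$, and let $\ia$ be an ideal of a commutative ring~$R$.
\begin{enumerate}
\item $E_n(R,\ia)$ is normal in $\GL_n(R)$, and $[E_n(R),\GL_n(R,\ia)]=E_n(R,\ia)$ \emph{(see~\cite{Suslin,Vas81})}.
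\item $E_n(R,\ia^2)\le E_n(\ia)$ \emph{(see~\cite{Tits,Vas86})}.
\item If $R$ is finitely generated, then $\GL_n(R)/E_n(R)$ is solvable \emph{(see~\cite{Bak})}. By item~\emph{1}, the group $\GL_n(R,\ia)/E_n(R,\ia)$ is then solvable as well.
\item $\SL_n(\Z[z_1,\dots,z_k])=E_n(\Z[z_1,\dots,z_k])$ \emph{(see~\cite{Suslin})}.
\end{enumerate}
\end{thm}

For a column $v$ and an alternating matrix $\Omega$ put
\begin{equation}\label{transv}
t(v,\Omega)=1+vv^\top\Omega .
\end{equation}
Since $v^\top\Omega v=0$, this matrix has determinant~$1$ and inverse $t(v,-\Omega)$. We have
$$
x_{ij}(a)=t\bigl(e_i,\,a(e_ie_j^\top-e_je_i^\top)\bigr),\qquad
g\,t(v,\Omega)\,g^{-1}=t(gv,\,g^{-\top}\Omega g^{-1}).
$$
So all conjugates of root elements lie in a single polynomial family, whose parameters are subject to no relations. Applying Theorem~\ref{Facts}(4) to generic $v$ and $\Omega$ gives the linear case of the uniform bound used in~\cite{BG}. We will work with the family itself.

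\smallskip

For bounded cohomology we refer to~\cite{Frigerio}. A bounded function $c\colon\Gamma\times\Gamma\to\R$ is a \emph{cocycle} if
$$
c(g,h)+c(gh,k)=c(g,hk)+c(h,k).
$$
A bounded cocycle is called \emph{homogeneous} if $c(g^i,g^j)=0$ for all $g\in\Gamma$ and $i,j\in\Z$. Each class in $H^2_b(\Gamma,\R)$ contains exactly one homogeneous cocycle (see~\cite{Bouarich,Frigerio}). Pullbacks and differences of homogeneous cocycles are homogeneous.

We say that $c$ is \emph{trivial on} a subgroup $L$ if it vanishes on $L\times L$. A homogeneous cocycle is trivial on every solvable subgroup, because amenable groups have no real bounded cohomology in positive degrees.

A homogeneous cocycle $c$ defines a central extension $\widehat\Gamma=\Gamma\times\R$ with the product
$$
(g,a)(h,b)=(gh,\,a+b+c(g,h)).
$$
We write $\widehat g=(g,0)$. The function $q(g,a)=a$ is a quasimorphism on $\widehat\Gamma$ satisfying $q(\gamma^j)=jq(\gamma)$. Hence $q$ is invariant under conjugation, and it vanishes on every subgroup on which it is bounded. If $\gamma,\gamma'\in\widehat\Gamma$ lie over $g,g'$, then
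\begin{equation}\label{cq}
c(g,g')=q(\gamma\gamma')-q(\gamma)-q(\gamma').
\end{equation}
In particular, $c$ is invariant under inner automorphisms of~$\Gamma$.

The next two lemmas are standard, and we include the short proofs.

\begin{lem}\label{Descent}
Let a homogeneous cocycle $c$ on $\Gamma$ be trivial on a normal subgroup~$N$. Then $c(g,h)$ depends only on $gN$ and $hN$. In particular, if $L\le\Gamma$, and either $c$ is trivial on $L$ or $LN/N$ is solvable, then $c$ is trivial on~$LN$.
\end{lem}

\begin{proof}
The set $N\times\{0\}$ is a subgroup of $\widehat\Gamma$. It is normal, because $q$ is invariant under conjugation. Let $\gamma\in\widehat\Gamma$ and $\eta\in N\times\{0\}$. Then $(\gamma\eta)^j\in\gamma^j(N\times\{0\})$, so $j\,|q(\gamma\eta)-q(\gamma)|\le\sup|c|$ for all $j\ge1$. Thus $q(\gamma\eta)=q(\gamma)$. By~\eqref{cq}, the cocycle $c$ descends to a homogeneous cocycle on $\Gamma/N$, and all the assertions follow.
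\end{proof}

\begin{lem}\label{Criterion}
Let $c$ be a homogeneous cocycle on a group $\Gamma$ generated by a set~$\Sigma$. Suppose that there is a bounded function $\ph\colon\Gamma\to\R$ such that
$$
c(u,g)=\ph(ug)-\ph(g)\qquad\text{for all }u\in\Sigma,\ g\in\Gamma.
$$
Then $c=0$.
\end{lem}

\begin{proof}
The function $(g,a)\mapsto a-\ph(g)$ is invariant under left multiplication by $\widehat u$ for $u\in\Sigma$. So $q$ is bounded, and hence zero, on the subgroup generated by these elements. This subgroup is contained in $\Gamma\times\{0\}$ and projects onto $\Gamma$. Therefore $\Gamma\times\{0\}$ is a subgroup, which means that $c=0$.
\end{proof}

\section{Proof of Theorem~\ref{Main}}

We begin with an informal outline of the argument.

It is enough to treat a polynomial ring $R$ over~$\Z$. Let $c$ be a homogeneous cocycle on $\SL_n(R)$, and let $\chi_g$ denote the characteristic polynomial of~$g$. We want to find a bounded function $\ph$ such that
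$$
c(u,g)=\ph(\chi_{ug})-\ph(\chi_g)
$$
for all root elements $u$ and all~$g$. Lemma~\ref{Criterion} will then give $c=0$.

If $g$ is a companion matrix and $u$ changes only its first row, this formula is just the cocycle identity. A general pair $(u,g)$ is linked to such a pair $(u',C)$ by a matrix $K$ with $gK=KC$ and $uK=Ku'$. If $K$ belonged to $\SL_n(R)$, we would be done. But $K$ is usually not invertible, and its rank varies over the spectrum of~$R$. Proposition~\ref{Compare} shows that $c(u,g)=c(u',C)$ nevertheless.

To prove it, we go down through the possible ranks of $K$. Where the rank is $m$, the problem reduces to lifting matrices from $\SL_m$ of a quotient ring. For $m\ge3$ this is done by Theorem~\ref{Facts}(3), and for $m\le1$ the groups involved are solvable. For $m=2$ there is no analogue of Theorem~\ref{Facts}(3), and a long product of transvections acquires uncontrolled denominators when it is lifted. Here we use the idea of~\cite{BG}. Instead of such a product we consider its conjugation action on the family~\eqref{transv}. This leaves only quotients of two members of the family to be lifted, and their denominators are bounded.

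The proposition needs the invariance of $c$ under conjugation by diagonal matrices. For this reason we apply it twice: first to $n\times2$ matrices, in order to obtain that invariance, and then to $n\times n$ matrices.

\medskip

We now give the details. Until the last step of the proof, $R=\Z[z_1,\dots,z_k]$, its field of fractions is $F$, and $c$ is a homogeneous cocycle on $G=\SL_n(R)=E_n(R)$, where $n\ge3$.

\begin{lem}\label{Parabolic}
Let $I\subseteq\{1,\dots,n\}$ and $|I|=m$. Let $g,g'\in G$ be block triangular of the same type with respect to $I$ and its complement. Suppose that their diagonal blocks are $b,b'\in\SL_m(R)$ on $I$ and the identity on the complement. Then $c(g,g')=c(b,b')$.
\end{lem}

\begin{proof}
For $m=n$ there is nothing to prove. For $m<n$, conjugation by a signed permutation matrix from $\SL_n(\Z)$ reduces us to the case $I=\{1,\dots,m\}$. Now apply Lemma~\ref{Descent} to the group of all matrices of the given shape and its abelian unipotent radical.
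\end{proof}

\begin{defn}
Let $2\le m\le n$ and $0\ne s\in R$. A matrix $A\in\GL_m(R_s)$ is \emph{$s$-admissible} if for all sufficiently large $N$ we have
$$
c(AbA^{-1},Ab'A^{-1})=c(b,b')\qquad\text{for all }b,b'\in\SL_m(R,s^N).
$$
We say that \emph{condition} $(\mathrm C_m)$ holds if, for every $s\ne0$, all elements of $\GE_m(R_s)$ are $s$-admissible.
\end{defn}

\begin{lem}\label{Diagonal}
\begin{enumerate}
\item Suppose that for every non-zero $\delta\in R$ the matrix $d=\diag(\delta,1,\dots,1)$ of size $m$ is $\delta$-admissible. Then $(\mathrm C_m)$ holds.
\item Condition $(\mathrm C_m)$ holds for $2\le m<n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a fixed $A\in\GL_m(R_s)$ there is $N_0$ such that conjugation by $A^{\pm1}$ maps $\SL_m(R,s^{N+N_0})$ into $\SL_m(R,s^N)$ for all~$N$. Hence the $s$-admissible matrices form a group. This group contains $\SL_m(R)$, and it contains $d$ whenever $\delta$ divides a power of~$s$. So it contains all invertible diagonal matrices over~$R_s$. Finally, $x_{ij}(a/s^l)$ is conjugate to $x_{ij}(a)$ by such a diagonal matrix.

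(2) Consider the following $n\times n$ matrices, which differ from the identity only in the rows and columns $1$ and $m+1$:
$$
A_1=\begin{pmatrix}1&0\\ \delta^{-1}&1\end{pmatrix},\qquad
\gamma=\begin{pmatrix}0&1\\-1&\delta\end{pmatrix},\qquad
A_2=\gamma A_1=\begin{pmatrix}\delta^{-1}&1\\0&\delta\end{pmatrix}.
$$
Let $b\in\SL_m(R,\delta)$. The matrix $A_1bA_1^{-1}$ has entries in $R$ and is block lower triangular with diagonal blocks $b$ and~$1$. Its conjugate $A_2bA_2^{-1}$ by $\gamma\in G$ is block upper triangular with diagonal blocks $d^{-1}bd$ and~$1$. By Lemma~\ref{Parabolic}, the matrix $d^{-1}$ is $\delta$-admissible, and hence so is~$d$.
\end{proof}

Now fix an $n\times r$ matrix $K$ over $R$, where $2\le r\le n$. Let $I_m$ be the ideal generated by its $m\times m$ minors; for $m>r$ it is zero. Put
$$
\Gamma=\{Z\in M_{r\times n}(R)\mid\det(1+KZ)=1\},\qquad Z\circ Z'=Z+Z'+ZKZ'.
$$
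This is a group with identity $0$, the inverse of $Z$ being $-Z(1+KZ)^{-1}$. The formulas
$$
\lambda(Z)=1+KZ,\qquad\rho(Z)=1+ZK
$$
define homomorphisms $\lambda\colon\Gamma\to\SL_n(R)$ and $\rho\colon\Gamma\to\SL_r(R)$. Consider the homogeneous cocycle
$$
\beta=\lambda^*c-\rho^*c
$$
on $\Gamma$. For an ideal $\ia$, let $\Gamma[\ia]$ be the normal subgroup of all $Z\equiv0\pmod\ia$.

\begin{lem}\label{Solvable}
\begin{enumerate}
\item Over any commutative $R$-algebra, a group under $\circ$ that consists of matrices $Z$ with $KZK=0$ is nilpotent.
\item The groups $\Gamma[\ia]/\Gamma[\ia^l]$ and $\Gamma/\Gamma[I_2^l]$ are solvable for every ideal $\ia$ and every $l\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) With the product $ZKZ'$, the matrices satisfying $KZK=0$ form a ring in which all triple products vanish. Its adjoint group is nilpotent.

(2) The group $\Gamma[\ia]/\Gamma[\ia^2]$ is abelian, which gives the first claim. Modulo $I_2$ we have $\det(1+KZ)=1+\tr(KZ)$ and $KZK=\tr(KZ)K$. So $KZK\equiv0\pmod{I_2}$ for all $Z\in\Gamma$, and $\Gamma/\Gamma[I_2]$ is nilpotent by item~1.
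\end{proof}

The analogue in $\Gamma$ of the family~\eqref{transv} is
$$
Y(x,\Omega)=xx^\top K^\top\Omega ,
$$
where $x\in R^r$ and $\Omega$ is an alternating $n\times n$ matrix over~$R$. We have
$$
\lambda(Y(x,\Omega))=t(Kx,\Omega),\qquad\rho(Y(x,\Omega))=t(x,K^\top\Omega K).
$$
Let $H\le\Gamma$ be generated by all $Y(x,\Omega)$. For an ideal $\ia$, let $H\{\ia\}$ be generated by all the quotients
$$
Y(x,\Omega)\circ Y(x',\Omega')^{-1},\qquad x\equiv x',\quad\Omega\equiv\Omega'\pmod\ia .
$$
Let also
$$
\mathcal A=\{(g,C)\in\SL_n(R)\times\SL_r(R)\mid gK=KC\}.
$$
This is a group, and it contains the image of the homomorphism $(\lambda,\rho)$.

\begin{lem}\label{Conjugates}
\begin{enumerate}
\item The image of $H$ under $(\lambda,\rho)$ is normal in~$\mathcal A$. The subgroups $H$ and $H\{\ia\}$ are normal in~$\Gamma$.
\item $H\{\ia+\ib\}=H\{\ia\}H\{\ib\}$.
\item $[\Gamma[\ia],H]\le H\{\ia\}$.
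\end{enumerate}
\end{lem}

\begin{proof}
For $(g,C)\in\mathcal A$ we have $g\lambda(Z)g^{-1}=\lambda(CZg^{-1})$ and $C\rho(Z)C^{-1}=\rho(CZg^{-1})$. Moreover,
\begin{equation}\label{action}
C\,Y(x,\Omega)\,g^{-1}=Y(Cx,\,g^{-\top}\Omega g^{-1}).
\end{equation}
Conjugation in $\Gamma$ by an element $W$ is the map $Z\mapsto\rho(W)Z\lambda(W)^{-1}$. This proves item~1.

If two pairs $(x,\Omega)$ and $(x',\Omega')$ are congruent modulo $\ia+\ib$, there is a third pair congruent to the first modulo $\ia$ and to the second modulo~$\ib$. This proves item~2.

By~\eqref{action}, conjugation by an element of $\Gamma[\ia]$ does not change the parameters of $Y(x,\Omega)$ modulo~$\ia$. This proves item~3.
\end{proof}

The next lemma is the local step. Let $M$ be the $m\times m$ submatrix of $K$ on a set of rows $I$ and a set of columns~$J$. Let $P$ be the $n\times m$ matrix formed by the columns of $K$ with indices in~$J$. Let $Q$ be the $m\times r$ matrix formed by the rows of $K$ with indices in~$I$.

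\begin{lem}\label{Local}
Let $m\ge2$, and assume $(\mathrm C_m)$. Let $\ia$ be a radical ideal such that $\beta$ is trivial on $\Gamma[\ia]$. Let $s\ne0$ be a multiple of $\det M$ such that $M\in\GE_m(R_s)$, and suppose that $I_{m+1}$ vanishes in the ring $S=(R/\ia)_s$. Then
$$
\theta\colon\Gamma\to\SL_m(S),\qquad\theta(Z)=1+M^{-1}QZP,
$$
is a homomorphism. For some $N\ge2$ the cocycle $\beta$ is trivial on the subgroup
$$
\Delta=\{Z\in\Gamma[\ia+sR]\mid\theta(Z)\text{ lies in the image of }\SL_m(R,s^N)\}.
$$
\end{lem}

\begin{proof}
The entries of $K-PM^{-1}Q$ are zero or, up to sign, minors of order $m+1$ divided by $\det M$. So $K=PM^{-1}Q$ over~$S$. It follows that $\theta$ is multiplicative and that $\det\theta(Z)=\det(1+KZ)=1$.

Put $\Gamma_0=\ker\theta\cap\Gamma[\ia+sR]$. This is a normal subgroup of $\Gamma$ containing $\Gamma[\ia]$. Since $R/\ia$ is reduced, its ideal generated by $s$ maps injectively to~$S$. Hence $\Gamma_0/\Gamma[\ia]$ embeds in the group of $r\times n$ matrices over $S$ under~$\circ$. For $Z\in\Gamma_0$ we have $QZP=0$ over $S$, and so $KZK=0$ over~$S$. By Lemmas~\ref{Solvable}(1) and~\ref{Descent}, the cocycle $\beta$ is trivial on~$\Gamma_0$.

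Choose $N\ge2$ large enough for the $s$-admissible matrix~$M$. For $b\in\SL_m(R,s^N)$, let $\iota(b)$ be the $r\times n$ matrix whose block on the rows $J$ and the columns $I$ is $(b-1)M^{-1}$, the other entries being zero. Since $sM^{-1}$ has entries in $R$, all entries of $\iota(b)$ lie in~$sR$. Direct multiplication gives the following:

--- $\lambda(\iota(b))$ is block triangular, with the block $MbM^{-1}$ on $I$ and the identity on the complement;

--- $\rho(\iota(b))$ is block triangular, with the block $b$ on $J$ and the identity on the complement;

--- $\iota$ is a homomorphism to $\Gamma[sR]$, and $\theta(\iota(b))$ is the image of~$b$.

By the first two statements and Lemma~\ref{Parabolic},
$$
\beta(\iota(b),\iota(b'))=c(MbM^{-1},Mb'M^{-1})-c(b,b')=0 .
$$
By the third one, $\Delta=\iota(\SL_m(R,s^N))\,\Gamma_0$. It remains to apply Lemma~\ref{Descent}.
\end{proof}

Note that if $\ip$ is a prime ideal and $\det M\notin\ip$, then $M\in\GL_m(R_\ip)=\GE_m(R_\ip)$. Hence $M\in\GE_m(R_s)$ for some multiple $s\notin\ip$ of $\det M$, and the same holds for every non-zero multiple of~$s$.

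\begin{prop}\label{Compare}
Assume $(\mathrm C_m)$ for $2\le m\le r$. Then for all $(g,C)\in\mathcal A$, all $x\in R^r$ and all alternating $\Omega$ we have
$$
c\bigl(t(Kx,\Omega),\,g\bigr)=c\bigl(t(x,K^\top\Omega K),\,C\bigr).
$$
\end{prop}

\begin{proof}
We first show, in three steps, that $\beta$ is trivial on~$H$. Since $R$ is Noetherian, we can choose an ideal $\ia$ that is maximal among the ideals for which $\beta$ is trivial on $\Gamma[\ia]$. By Lemmas~\ref{Solvable}(2) and~\ref{Descent}, this ideal is radical.

\smallskip

\emph{Step 1: rank at least $3$.} We claim that $I_3\subseteq\ia$. Otherwise some minimal prime $\ip$ over $\ia$ does not contain~$I_3$. Let $m\ge3$ be the rank of $K$ over the field of fractions of $\overline R=R/\ip$, and let $M$ be an $m\times m$ submatrix with $\det M\notin\ip$. Choose a multiple $s\notin\ip$ of $\det M$ such that $M\in\GE_m(R_s)$ and $s$ lies in all the other minimal primes over~$\ia$. Then $S=(R/\ia)_s=\overline R_s$, and $I_{m+1}$ vanishes in~$S$. So Lemma~\ref{Local} applies and gives $N$ and~$\Delta$.

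Put $\ib=\ia+s^{N+1}R$. Then $\theta(\Gamma[\ib])\le\SL_m(\overline R,s^N)$. By Theorem~\ref{Facts}(3), some term $\Gamma'$ of the derived series of $\Gamma[\ib]$ satisfies $\theta(\Gamma')\le E_m(\overline R,s^N)$. The latter group is the image of $E_m(R,s^N)$, so $\Gamma'\le\Delta$. Thus $\beta$ is trivial on $\Gamma'$, and by Lemma~\ref{Descent} it is trivial on $\Gamma[\ib]$. Since $s\notin\ip$, the ideal $\ib$ is strictly larger than~$\ia$. This contradicts the choice of~$\ia$.

\smallskip

\emph{Step 2: rank $2$.} Let $\ip$ be any prime ideal that does not contain~$I_2$. Choose a $2\times2$ submatrix $M$ and a multiple $s\notin\ip$ of $\det M$ with $M\in\GE_2(R_s)$. By Step~1, Lemma~\ref{Local} applies with $m=2$ and gives $N$ and~$\Delta$. We claim that
\begin{equation}\label{ranktwo}
H\{s^{N+4}R\}\le\Delta .
\end{equation}

For a pair $(x,\Omega)$ put $\xi=M^{-1}Qx\in s^{-1}R^2$, and consider
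$$
y(x,\Omega)=t(\xi,P^\top\Omega P)\in\SL_2(R_s).
$$
Over $S$ we have $Kx=P\xi$, so $\theta(Y(x,\Omega))$ is the image of $y(x,\Omega)$. The entries of $y(x,\Omega)^{\pm1}$ lie in $s^{-2}R$. If $(x,\Omega)\equiv(x',\Omega')$ modulo $s^{N+4}$, then the entries of $y(x,\Omega)-y(x',\Omega')$ lie in $s^{N+2}R$. Therefore
$$
y(x,\Omega)\,y(x',\Omega')^{-1}\in\SL_2(R,s^N).
$$
Also $Y(x,\Omega)\circ Y(x',\Omega')^{-1}\in\Gamma[sR]$. This proves~\eqref{ranktwo}, and so $\beta$ is trivial on $H\{s^{N+4}R\}$.

\smallskip

\emph{Step 3: rank at most $1$.} Let $\ic$ be the ideal generated by the elements $s^{N+4}$ obtained in Step~2 for all such~$\ip$. Finitely many of them generate it. By Lemmas~\ref{Conjugates}(1),(2) and~\ref{Descent}, the cocycle $\beta$ is trivial on $H\{\ic\}$.

Every prime ideal containing $\ic$ contains $I_2$, so $I_2^l\subseteq\ic$ for some~$l$. Hence $H/(H\cap\Gamma[\ic])$ is solvable by Lemma~\ref{Solvable}(2). The group $(H\cap\Gamma[\ic])/H\{\ic\}$ is abelian by Lemma~\ref{Conjugates}(3). Thus $H/H\{\ic\}$ is solvable, and $\beta$ is trivial on~$H$.

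\smallskip

To finish the proof, consider the homogeneous cocycle
$$
\bigl((g,C),(g',C')\bigr)\mapsto c(g,g')-c(C,C')
$$
on $\mathcal A$. We have shown that it is trivial on the image of $H$, which is a normal subgroup. By Lemma~\ref{Descent}, it vanishes whenever its first argument belongs to this image. This is the required equality.
\end{proof}

Now we turn to companion matrices. Let $p=X^r+a_1X^{r-1}+\dots+a_r$ be a polynomial over $R$ with $a_r=(-1)^r$. Denote by $C_p\in\SL_r(R)$ the matrix with first row $(-a_1,\dots,-a_r)$, with ones on the subdiagonal and zeros elsewhere. Its characteristic polynomial is~$p$.

Let $U$ be the abelian group generated by the elements $x_{1j}(a)$, $2\le j\le r$. Left multiplication by $U$ permutes the matrices $C_p$ simply transitively. Fix one of these matrices $w$, and put
$$
\ph_r(p)=c(C_pw^{-1},w).
$$
This is a bounded function of~$p$. The cocycle $c$ is trivial on $U$, and $C_pw^{-1}\in U$. So the cocycle identity gives
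\begin{equation}\label{comp}
c(u',C_p)=\ph_r(p')-\ph_r(p)\qquad\text{if }u'\in U\text{ and }u'C_p=C_{p'} .
\end{equation}

\begin{lem}\label{Feedback}
Let $2\le r\le n$, and assume $(\mathrm C_m)$ for $2\le m\le r$. Let $g\in G$, $v\in R^n$ and $p(g)v=0$, with $p$ as above. Let $u=t(v,\Omega)$, where $\Omega$ is any alternating matrix. Then
$$
c(u,g)=\ph_r(p')-\ph_r(p),\qquad\text{where }p'=p\,\chi_{ug}/\chi_g .
$$
\end{lem}

\begin{proof}
Define columns $v_1=v$ and $v_{j+1}=gv_j+a_jv$ for $1\le j<r$, and let $K=(v_1,\dots,v_r)$. The equality $p(g)v=0$ says that $gv_r=-a_rv$. Hence $gK=KC_p$ and $Ke_1=v$. The matrix
$$
u'=t(e_1,K^\top\Omega K)=1+e_1v^\top\Omega K
$$
belongs to $U$, because $v^\top\Omega v=0$. Write $u'C_p=C_{p'}$. By Proposition~\ref{Compare} and~\eqref{comp},
$$
c(u,g)=c(u',C_p)=\ph_r(p')-\ph_r(p).
$$
It remains to compute $p'$. The formula for the determinant of a rank one perturbation gives
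$$
\frac{\chi_{ug}}{\chi_g}=1-v^\top\Omega\,g(X-g)^{-1}Ke_1=1-v^\top\Omega K\,C_p(X-C_p)^{-1}e_1=\frac{p'}{p}. \qedhere
$$
\end{proof}

By Lemma~\ref{Diagonal}(2), the last lemma is already available for $r=2$.

\begin{lem}\label{Quadratic}
Let $g\in G$ and $\tau\in R$.
\begin{enumerate}
\item If $(g^2-\tau g+1)e_1=0$, then $c(x_{1j}(a),g)=0$ for all $j\ge2$ and $a\in R$.
\item If $(h^2-\tau h+1)e_1=0$ for $h=g^{-\top}$, then $c(x_{j1}(a),g)=0$ for all $j\ge2$ and $a\in R$.
\end{enumerate}
\end{lem}

\begin{proof}
For $b\in E_2(R)$, let $p_b$ be its characteristic polynomial as a $2\times2$ matrix. Lemma~\ref{Feedback}, with $v=e_1$ or $v=e_2$, gives
$$
c(u,b)=\ph_2(p_{ub})-\ph_2(p_b)
$$
for every root element $u$ of $E_2(R)$. By Lemma~\ref{Criterion}, the cocycle $c$ is trivial on $E_2(R)$. For $r=2$ all the matrices $C_p$ lie in $E_2(R)$, so $\ph_2=0$. Now item~1 follows from Lemma~\ref{Feedback} with $p=X^2-\tau X+1$ and $v=e_1$.

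Item~1 has been proved for every homogeneous cocycle on~$G$. Applying it to the pullback of $c$ under the automorphism $g\mapsto g^{-\top}$, we get item~2.
\end{proof}

In the next lemma an element $b$ is again studied through a conjugate, this time $bd^{-1}b^{-1}$ for a fixed diagonal matrix~$d$.

\begin{lem}\label{Top}
Condition $(\mathrm C_n)$ holds.
\end{lem}

\begin{proof}
Let $0\ne\delta\in R$ and $d=\diag(\delta,1,\dots,1)\in\GL_n(F)$. Write $b^d=dbd^{-1}$. On the group of all $b\in G$ with $b^d\in G$, consider the homogeneous cocycle
$$
c'(b,b')=c(b^d,b'^d)-c(b,b').
$$
This group contains the subgroup $E$ generated by the set $\Sigma$ of all elements
$$
x_{1j}(a),\qquad x_{j1}(\delta a),\qquad x_{ij}(a)\qquad(i,j\ge2,\ a\in R).
$$
We first prove that $c'$ is trivial on~$E$.

For $b\in E$ put $D(b)=b^db^{-1}=d\cdot bd^{-1}b^{-1}\in G$. Let $\Pi\subseteq F^n$ be a plane containing $e_1$ and $be_1$. The images of $d-1$ and $bd^{-1}b^{-1}-1$ lie in $\Pi$. So $D(b)$ preserves $\Pi$ and acts trivially on $F^n/\Pi$. Its restriction to $\Pi$ therefore has determinant $1$ and trace $\tr D(b)-n+2\in R$. By the Cayley--Hamilton theorem, $D(b)$ satisfies the hypothesis of Lemma~\ref{Quadratic}(1).

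The same argument applies to $D(b)^{-\top}=d^{-1}\cdot b^{-\top}db^\top$, so the hypothesis of Lemma~\ref{Quadratic}(2) holds too. For $u\in\Sigma$, the element $u^{-1}u^d$ is $x_{1j}((\delta-1)a)$, $x_{j1}((1-\delta)a)$ or~$1$. Consequently,
\begin{equation}\label{zero}
c(u^{-1}u^d,D(b))=0\qquad\text{for all }u\in\Sigma,\ b\in E.
\end{equation}

In the extension $\widehat G$ put
$$
\widetilde D(b)=\widehat{b^d}\cdot\widehat b^{\,-1},\qquad\psi(b)=q(\widetilde D(b))=c(b^d,b^{-1}).
$$
The function $\psi$ is bounded. For $u\in\Sigma$, the definition of the product in $\widehat G$ gives
$$
\widetilde D(ub)=\widehat{u^d}\cdot\widetilde D(b)\cdot\widehat u^{\,-1}\cdot\bigl(1,-c'(u,b)\bigr).
$$
The elements $u$ and $u^d$ lie in one root subgroup, on which $c$ is trivial. Hence $\widehat u^{\,-1}\widehat{u^d}=(u^{-1}u^d,0)$. Using the conjugation invariance of $q$, and then~\eqref{cq} and~\eqref{zero}, we obtain
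$$
\psi(ub)=q\bigl((u^{-1}u^d,0)\,\widetilde D(b)\bigr)-c'(u,b)=\psi(b)-c'(u,b).
$$
By Lemma~\ref{Criterion}, applied to the function $-\psi$, the cocycle $c'$ is trivial on~$E$.

By Theorem~\ref{Facts}(2) we have $E_n(R,\delta^2)\le E_n(\delta R)\le E$. By items~1 and~4 of the same theorem, $\SL_n(R,\delta^2)/E_n(R,\delta^2)$ is abelian. Lemma~\ref{Descent} now shows that $c'$ is trivial on $\SL_n(R,\delta^2)$. So $d$ is $\delta$-admissible, and Lemma~\ref{Diagonal}(1) completes the proof.
\end{proof}

We are ready to prove Theorem~\ref{Main}.

\begin{proof}
First let $R=\Z[z_1,\dots,z_k]$, and let $c$ be a homogeneous cocycle on $G=E_n(R)$. By Lemmas~\ref{Diagonal}(2) and~\ref{Top}, we may apply Lemma~\ref{Feedback} with $r=n$, $p=\chi_g$ and $v=e_i$. It gives
$$
c(u,g)=\ph_n(\chi_{ug})-\ph_n(\chi_g)
$$
for every root element $u$ and every $g\in G$. By Lemma~\ref{Criterion}, we have $c=0$.

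Now let $R$ be arbitrary, let $c$ be a homogeneous cocycle on $\Lambda$, and let $g,h\in\Lambda$. Choose a finitely generated subring $R_0$ with $g,h\in\GL_n(R_0)$. The group $E_n(R_0)$ is a quotient of some $E_n(\Z[z_1,\dots,z_k])$. The pullback of $c$ to the latter group is zero, so $c$ is trivial on $E_n(R_0)$. By Theorem~\ref{Facts}(3) and Lemma~\ref{Descent}, it is trivial on $\Lambda\cap\GL_n(R_0)$. Thus $c(g,h)=0$.

Every class in $H^2_b(\Lambda,\R)$ contains a homogeneous cocycle, so the theorem is proved.
\end{proof}

\section{Proof of Theorem~\ref{Quasi}}

\begin{proof}
(1) Let $f$ be a quasimorphism on $E_n(R)$. Its homogenization $\overline f(g)=\lim_j f(g^j)/j$ satisfies $|f-\overline f|\le D(f)$. The coboundary of $\overline f$ is a homogeneous cocycle, so it is zero by Theorem~\ref{Main}. Thus $\overline f$ is a homomorphism. Since $E_n(R)$ is perfect, $\overline f=0$, and therefore
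\begin{equation}\label{bound}
|f(g)|\le D(f)\qquad\text{for all }g\in E_n(R).
\end{equation}
The stable commutator length vanishes by Bavard's theorem~\cite{Bavard}. For a field $F$ the ring $F[x]$ is Euclidean, so $\SL_n(F[x])=E_n(F[x])$.

(2) Every product of $\ell$ root elements, over any ring, is a specialization of one of the finitely many generic products
$$
g=x_{i_1j_1}(z_1)\cdots x_{i_\ell j_\ell}(z_\ell)\in E_n(\Z[z_1,\dots,z_\ell]).
$$
By item~1, the power $g^j$ of each generic product is a product of $o(j)$ commutators. By Theorem~\ref{Step}, it is then a product of $o(j)$ root elements. Specializing these expressions proves the claim.

(3) For distinct $i,j,l$ we have $x_{ij}(a)=[x_{il}(1),x_{lj}(a)]$, so $\nu(x_{ij}(a))\le2\nu(x_{il}(1))$. Hence $\nu$ is bounded on the root elements, and item~2 applies.

(4) Property~(TT) passes to quotients, so we may assume that $R=\Z[z_1,\dots,z_k]$. Let $b$ be a quasi-cocycle for a unitary representation on~$V$. Write $V=V_0\oplus V_0^\perp$, where $V_0$ is the space of invariant vectors, and let $b=b_0+b_1$ accordingly. The component $b_1$ is bounded by Theorem~\ref{MimTT}.

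For some constant $D$ we have $\|b_0(gh)-b_0(g)-b_0(h)\|\le D$ for all $g,h$. So for each unit vector $\xi\in V_0$ the function $\mathrm{Re}\,\langle b_0(g),\xi\rangle$ is a quasimorphism of defect at most~$D$. By~\eqref{bound}, it is bounded by~$D$. Hence $\|b_0(g)\|\le D$ for all~$g$.
\end{proof}

\section{Counterexamples in rank one and for symplectic groups}

In this section we recall known examples which show that Theorem~\ref{Main} does not extend to $n=2$, nor to all Chevalley groups of rank $>1$.

\begin{prop}
For every $l\ge1$ we have $H^2_b(\Sp_{2l}(\R),\R)\ne0$. In particular, $H^2_b(E_2(\R),\R)\ne0$.
\end{prop}

\begin{proof}
The universal cover of $\Sp_{2l}(\R)$ is perfect and carries a non-zero homogeneous quasimorphism, the symplectic rotation number (see~\cite{BarGhys}). The coboundary of this quasimorphism descends to a homogeneous cocycle on $\Sp_{2l}(\R)$. This cocycle is not zero, since a perfect group has no non-zero homomorphisms to~$\R$. For the last claim note that $E_2(\R)=\Sp_2(\R)$.
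\end{proof}

\begin{rem}
For $n=2$, conjugation by $\diag(-1,1)$ changes the sign of this cocycle. So it is the invariance under diagonal matrices that fails. In Lemma~\ref{Diagonal}(2) we obtained this invariance for $\SL_2$ by using a third coordinate.

Theorem~\ref{Quasi}(1) also fails for $n=2$, because $E_2(\Z)=\SL_2(\Z)$ has unbounded quasimorphisms. For $n\ge3$ it cannot be strengthened to a bound on the commutator length itself, as the ring $\C[x]$ shows~\cite{DV}.
\end{rem}

\end{document}
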